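# Positive operators without invariant subspaces: Bishop operators with a second term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that every positive operator on an infinite-dimensional Banach lattice has a nontrivial closed invariant subspace. It fails on $L^p[0,1)$ for every $1\le p<\infty$, and on $\ell^2$. For every irrational $\alpha$, a counterexample is given by
$$Tf(x)=a(x)f(x+\alpha)+b(x)f(x),\qquad a,b\ge0,$$
on the $L^p$ spaces of a $\sigma$-finite rotation-invariant measure. Every Bishop operator is a norm limit of positive quasinilpotent counterexamples.

## 1. Introduction

Call a bounded operator *transitive* if it has no nontrivial closed invariant subspace. An operator on a function space is *positive* if it preserves nonnegative functions. Bishop proposed the positive operators
$$T_\alpha f(x)=x\,f(\{x+\alpha\}),\qquad \alpha\text{ irrational},$$
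as candidates for transitive operators on $L^2[0,1)$.

### Previous results

**Bishop operators.** Davie [6], Flattot [7], and Chamizo, Gallardo-Gutiérrez, Monsalve-López and Ubis [4] found hyperinvariant subspaces for increasingly large sets of $\alpha$. Gallardo-Gutiérrez and Monsalve-López [8] and Tcaciuc [15] recently settled all $\alpha$, using the Haagerup–Schultz theorem [10]. Their work covers all ergodic weighted translations of a nonatomic standard probability space with log-integrable weight. For a weight that is not log-integrable, the invariant projections on which this method relies need not exist [13].

**Transitive operators.** A transitive operator on Hilbert space was constructed in [5]. Badea [3] obtained quasinilpotent and real examples, and Mathur and Gupta [12] treated $L^p$ for $1<p<\infty$. These constructions rest on cancellation between multipliers of different signs or arguments, and do not provide positive operators.

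**Positive operators.** It has long been conjectured that no positive operator on an infinite-dimensional Banach lattice is transitive; see [1, Chapter 10] and [2]. This is true on $C(K)$ by Krein's theorem. Abramovich, Aliprantis and Burkinshaw proved it for quasinilpotent positive operators on $\ell^p$ (see [1]), and Grivaux [9] proved it for tridiagonal positive operators on $\ell^p$. In the other direction, Sirotkin [14] modified Read's transitive operator on $\ell^1$ so that its matrix has only one negative entry. To my knowledge, no positive transitive operator was known on any infinite-dimensional Banach lattice.

### New results

**Theorem A.** Let $\alpha$ be irrational and let $\mathbb T=\mathbb R/\mathbb Z$.

1. There are a nonatomic $\sigma$-finite Borel measure $\nu$ on $\mathbb T$, invariant under $x\mapsto x+\alpha$, and bounded Borel functions $a,b\ge0$, such that
$$Tf(x)=a(x)f(x+\alpha)+b(x)f(x)$$
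is transitive on $L^p(\nu)$ for every $1\le p<\infty$.
2. Let $1\le p<\infty$ and $\varepsilon>0$. There are a $(1+\varepsilon)$-bi-Lipschitz homeomorphism $h$ of $\mathbb T$, conjugate to the rotation by $\alpha$, and bounded functions $a,b\ge0$, such that $f\mapsto a\,(f\circ h)+bf$ is transitive on $L^p[0,1)$ with Lebesgue measure.

**Theorem B.** For every irrational $\alpha$ and every $1\le p<\infty$, the Bishop operator $T_\alpha$ is a norm limit of positive, quasinilpotent, transitive operators on $L^p[0,1)$.

**Theorem C.** There is a transitive operator on $\ell^2$ whose matrix in the standard basis has all entries strictly positive.

We work over $\mathbb C$. The theorems also hold over $\mathbb R$, because a real invariant subspace can be complexified.

### Method

The passage from matrices to a transitive operator (Section 3) adapts the "split and reach" criterion of [5], as presented in [3, Lemma 2.3] and [12]. We need a version that allows nonnilpotent matrices and $p=1$, and we prove it in full.

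The main new ingredient is a way to meet the criterion without cancellation (Section 4). Two copies of a matrix are separated by shifting the spectrum of one of them. They are then joined by a long bidiagonal matrix that is almost diagonal. This step was suggested by the approximation of normal operators by nilpotents (see [11]). Theorems B and C each need one further construction. None of the proofs depends on the cited papers.

I do not settle the one-term case $b=0$ for arbitrary weights, or the case of positive operators on $\ell^p$ with $p\ne2$.

## 2. Two lemmas on matrices

For a square matrix $A$, let $\|A\|$ be the largest absolute row or column sum. This is an algebra norm, and it dominates every $\ell^p$ operator norm. The norm of a direct sum is the largest norm of a summand. Write $\rho(A)$ for the spectral radius.

A matrix $t$ is *cyclic* if it has a cyclic vector, or equivalently if its eigenspaces are one-dimensional. In that case its commutant is $\mathbb C[t]$.

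We often use that a polynomial is Lipschitz on the ball of radius $r$ of any Banach algebra, with a constant depending only on the polynomial and $r$. In particular, the constant does not depend on the size of the matrices.

Put $K=[0,2]$ and
$$\mathcal B(t)=\{A\in t^2\mathbb C[t]:\|A\|\le1\},\qquad \mathcal N(t)=\{A\in\mathcal B(t):A\text{ nilpotent}\}.$$
Both sets are unit balls of linear spaces. If $t$ is invertible, then $t^2\mathbb C[t]=\mathbb C[t]$.

**Lemma 1.** Let $\sigma(t)\subset K$ and $\gamma>0$. There is a finite set $\mathcal Q(t,\gamma)$ of polynomials such that, for every $A\in\mathcal B(t)$, some $q\in\mathcal Q(t,\gamma)$ satisfies
$$\|q(t)-A\|<\gamma,\qquad \max_K|q|<\rho(A)+\gamma .$$

*Proof.* Write $A=q_0(t)$, so that $|q_0|\le\rho(A)$ on $\sigma(t)$. Choose a continuous $\phi:K\to[0,1]$ that equals $1$ near $\sigma(t)$ and satisfies $|\phi q_0|\le\rho(A)+\gamma/2$.

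Let $\chi$ be the characteristic polynomial of $t$. The function $(1-\phi)q_0/\chi$ is continuous on $K$, so it can be uniformly approximated by a polynomial $r$. Then $q=q_0-\chi r$ satisfies $q(t)=A$ and is uniformly close to $\phi q_0$ on $K$.

For fixed $q$, both required inequalities are open conditions on $A$. Compactness of $\mathcal B(t)$ gives a finite set. ∎

**Lemma 2.** Let $S$ be cyclic, and let $c$ be an eigenvalue of algebraic multiplicity $M>k+l$. Suppose
$$v\notin\operatorname{ran}(S-c)^k,\qquad \psi\notin\operatorname{ran}(S^{\mathsf T}-c)^l .$$
Then $\psi^{\mathsf T}Av\ne0$ for some $A\in\mathcal N(S)$.

*Proof.* Let $\Pi$ be the spectral projection at $c$. The restriction $n$ of $S-c$ to $\operatorname{ran}\Pi$ is a single Jordan block of size $M$. Since $S-c$ is invertible on $\ker\Pi$, we have $\Pi v\notin\operatorname{ran}n^k$. Hence
$$n^2\mathbb C[n]\,\Pi v\supset\operatorname{ran}n^{k+1}=\ker n^{M-k-1}\supset\ker(S-c)^l .$$
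The hypothesis on $\psi$ says that it does not annihilate the last space. So $\psi^{\mathsf T}Av\ne0$ for some $A=(S-c)^2q(S)\Pi$. This matrix is nilpotent and lies in $S^2\mathbb C[S]$; when $c\ne0$, already $\Pi$ lies there. Normalize $A$. ∎

## 3. From matrices to a transitive operator

A *model over $t$* is a matrix that, up to a permutation of the indices, is a direct sum of copies of $t$ and of $1\times1$ matrices with entries in $K$. Either kind of summand may be absent.

**Definition.** Let $t$ be indexed by $I$, and let $S$ be indexed by $I^-\sqcup I^+\sqcup J$, where $I^\pm$ are copies of $I$. Suppose that both matrices have spectrum in $K$. For $R\ge1$, call a pair of vectors $(v,\psi)$ *$R$-admissible* if
$$\|v\|_\infty,\ \|\psi\|_\infty\le R,\qquad \|v|_{I^-}\|_\infty,\ \|\psi|_{I^+}\|_\infty\ge1/R .$$
We call $S$ a *$(\tau,R)$-extension* of $t$ if the following hold.

- **(E1)** $\|S-t\oplus t\oplus N\|\le\tau$ for some model $N$ over $t$.
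- **(E2)** Given $A_\pm\in\mathcal B(t)$, put $r=\max\rho(A_\pm)$. There are $A\in\mathcal B(S)$ and a matrix $B$ with
$$\|A-A_-\oplus A_+\oplus B\|\le\tau,\qquad \|B\|\le r,\qquad \rho(A)\le r+\tau .$$
- **(E3)** For every $R$-admissible $(v,\psi)$ there is $A\in\mathcal N(S)$ with $\psi^{\mathsf T}Av\ne0$.

### Towers

Let $t_n$ be matrices indexed by sets $I_n$ of size $d_n$. Suppose $t_{n+1}$ is a $(\tau_n,4^n)$-extension of $t_n$, with model $N_n$ indexed by $J_n$. Put
$$\Phi_n(v,\psi)=\max_{A\in\mathcal N(t_n)}|\psi^{\mathsf T}Av| .$$
For $n\ge1$, (E3) and compactness show that $\Phi_n$ has a positive minimum $\mu_n$ on the $4^{n-1}$-admissible pairs.

Put $\Lambda=\max(\|t_0\|,2)+1$. We call the sequence a *tower* if:

- **(a)** $\tau_0\le1/4$, and $\tau_n\le\min(\tau_{n-1}/2,\ 4^{-n}\mu_n)$ for $n\ge1$;
- **(b)** $\|q(V)-q(V')\|\le2^{-n}$ whenever $q\in\mathcal Q(t_n,2^{-n})$ and $V,V'$ are operators of norm at most $\Lambda$ with $\|V-V'\|\le4\tau_n$.

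These conditions only ask that $\tau_n$ be small in terms of data fixed before $t_{n+1}$ is chosen. So towers exist in any class of matrices whose members have $(\tau,R)$-extensions in the class for all $\tau$ and $R$.

### The limit operator

Let $Y=\{-,+\}^{\{0,1,2,\dots\}}$ carry the fair coin-tossing measure $P$. Give $X_n=I_n\times Y$ the measure $2^{-n}(\text{counting}\times P)$. Embed $X_n$ in $X_{n+1}$ by
$$(i,(s,y))\mapsto(i^s,y),\qquad s\in\{-,+\},$$
where $i^s$ is the copy of $i$ in $I_n^s$. These embeddings preserve measure. The union $(X,\nu)$ is nonatomic and $\sigma$-finite, and $X_{n+1}\setminus X_n=J_n\times Y$.

For a function $f$ on $X$, put $f_n(y)=(f(i,y))_{i\in I_n}$. A matrix $A$ indexed by $I_n$, possibly depending on $y$, defines an operator $\widehat A$ by
$$(\widehat Af)_n(y)=A(y)f_n(y),\qquad \widehat Af=0\text{ off }X_n.$$
Its norm on $L^p(X)$ is at most $\sup_y\|A(y)\|$. In the same way, $N_j$ acts on $L^p(J_j\times Y)$. Put
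$$T_n=\widehat{t_n}\oplus\bigoplus_{j\ge n}\widehat{N_j}.$$
By (E1), $\|T_n\|\le\Lambda$ and $\|T_{n+1}-T_n\|\le\tau_n$. So $T_n$ converges in norm to an operator $T$. This operator is also the strong limit of $\widehat{t_n}=T_n1_{X_n}$.

By (E1), a model over $t_{j+1}$ is within $\tau_j$ of a model over $t_j$. Hence every $N_j$ with $j\ge n$ is within $2\tau_n$ of a model over $t_n$. Substituting these models in $T_n$ gives an operator $T_n'$ with
$$T_n'=\widehat{t_n}\oplus Z_n,\qquad \|T-T_n'\|\le4\tau_n. \tag{1}$$
Here $Z_n$ acts on $L^p(X\setminus X_n)$ as a direct sum of amplifications of $t_n$ and of scalars from $K$.

**Proposition 3.** The limit operator of a tower is transitive on $L^p(X)$ for every $1\le p<\infty$.

*Proof.* Suppose not. By Hahn–Banach there are unit vectors $f\in L^p$ and $g\in L^{p'}$ with $\langle q(T)f,g\rangle=0$ for all polynomials $q$. Here $\langle f,g\rangle=\int fg\,d\nu$.

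*Step 1: constant matrices.* Let $A\in\mathcal B(t_m)$ and choose $q\in\mathcal Q(t_m,2^{-m})$ by Lemma 1. Then $\|q(t_m)\|\le2$ and $\max_K|q|\le2$, so $\|q(Z_m)\|\le2$. By (1) and (b),
$$|\langle\widehat Af,g\rangle|\le\varepsilon_m:=2^{1-m}+2\|f1_{X\setminus X_m}\|_p . \tag{2}$$
Since $p<\infty$, we have $\varepsilon_m\to0$.

*Step 2: matrices depending on $y$.* Fix $n$. Let $A_n:Y\to\mathcal N(t_n)$ depend only on the first $m-n$ coordinates. Put $s_j=\sum_{n\le i<j}\tau_i\le2\tau_n$.

For $n\le j\le m$ we construct $A_j:Y\to\mathcal B(t_j)$, depending only on the first $m-j$ coordinates, and an operator $B_j$ on $L^p(X_j\setminus X_n)$, such that
$$\rho(A_j(y))\le s_j,\qquad \|B_j\|\le s_j,\qquad \|\widehat{A_j}-\widehat{A_n}\oplus B_j\|\le s_j .$$
These conditions hold for $j=n$, because $A_n(y)$ is nilpotent. Given $A_j$, obtain $A_{j+1}(y)$ by applying (E2) to $A_j(-,y)$ and $A_j(+,y)$. The resulting matrices $B(y)$ have norm at most $s_j$ and act on the new set $J_j\times Y$. Take $B_{j+1}=B_j\oplus\widehat B$. The other two bounds increase by at most $\tau_j$, which completes the induction.

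The function $A_m$ is constant, and $\|\widehat{A_m}-\widehat{A_n}\|\le4\tau_n$. For a given $A_n$, the integer $m$ can be arbitrarily large. So (2) gives
$$2^{-n}\Big|\int_Y g_n(y)^{\mathsf T}A_n(y)f_n(y)\,dP\Big|\le4\tau_n .$$

The linear functional $A\mapsto g_n(y)^{\mathsf T}Af_n(y)$ on the span of $\mathcal N(t_n)$ has norm $\Phi_n(f_n(y),g_n(y))$. It is an integrable function of $y$, so it can be approximated in $L^1$ by functions of finitely many coordinates. Taking the supremum over $A_n$ therefore gives
$$2^{-n}\int_Y\Phi_n(f_n(y),g_n(y))\,dP\le4\tau_n . \tag{3}$$

*Step 3: many fibres are admissible.* Choose $c>0$ such that $\{|f|\ge c\}$ and $\{|g|\ge c\}$ have positive measure. By martingale convergence, for all large $n$ there are $i,j\in I_{n-1}$ with
$$P(|f(i,y)|<c)\le\tfrac1{16},\qquad P(|g(j,y)|<c)\le\tfrac1{16}.$$
It follows that $P(|f(i^-,y)|<c)\le1/8$ and $P(|g(j^+,y)|<c)\le1/8$.

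By Markov's inequality, each of $\|f_n(y)\|_\infty$ and $\|g_n(y)\|_\infty$ exceeds $4^{n-1}$ with probability at most $2^n/4^{n-1}$. Thus, for large $n$, the pair $(f_n(y),g_n(y))$ is $4^{n-1}$-admissible with probability at least $1/2$. Now (3) and (a) give
$$2^{-n-1}\mu_n\le4^{1-n}\mu_n,$$
which is false for $n\ge4$. ∎

## 4. Bidiagonal bridges

Let $t$ be a $d\times d$ matrix, let $\varphi$ be a cyclic vector for $t^{\mathsf T}$, and let $w>0$. *Appending* a list $c_1,\dots,c_m$ to $t$ means forming the operator on $\mathbb C^{d+m}$ given by
$$t'(v,x)=(tv,\ c_1x_1+w\varphi^{\mathsf T}v,\ c_2x_2+wx_1,\ \dots,\ c_mx_m+wx_{m-1}).$$
Fix $R\ge1$. Call $\xi=(v,x)$ *good* if $\|\xi\|_\infty\le R$ and $\|v\|_\infty\ge1/R$.

The next lemma is the key step. However small $w$ is, one can force every good vector to have a spectral component at one prescribed point.

**Lemma 4.** Let $\Delta$ be an interval containing $\sigma(t)$, and let $c\in\Delta$. One can append a list $c_1,\dots,c_m\in\Delta$ so that no good vector lies in $\operatorname{ran}(t'-c)^{d+m}$.

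*Proof.* Let $F_\xi(z)$ be the last coordinate of $(z-t')^{-1}\xi$. For the empty list, put $F_v(z)=\varphi^{\mathsf T}(z-t)^{-1}v$ instead. A vector in $\operatorname{ran}(t'-c)^{d+m}$ has no spectral component at $c$, so its function $F_\xi$ has no pole there. It is therefore enough to make $c$ a pole of $F_\xi$ for every good $\xi$.

Choose a sequence $\lambda_0,\dots,\lambda_r=c$ in $\Delta$ that visits every point of $\sigma(t)$ and satisfies $|\lambda_{k+1}-\lambda_k|<w$. We show by induction on $k$ that some list has the following property:

$(*_k)$ For every good $\xi$, the function $F_\xi$ has a pole in $\{\lambda_k,\dots,\lambda_r\}$.

The empty list satisfies $(*_0)$. Indeed, if $v\ne0$ then $F_v\ne0$, since $\varphi$ is cyclic. As $F_v$ vanishes at infinity, it has a pole in $\sigma(t)$.

Suppose a list satisfies $(*_k)$. Extend it by $\ell$ copies of $\lambda=\lambda_{k+1}$, and put $u=(z-\lambda)/w$. Solving the bidiagonal system gives
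$$F_{(\xi,x)}=u^{-\ell}\Big(F_\xi+\frac1w\sum_{j=1}^{\ell}x_ju^{j-1}\Big), \tag{4}$$
where $x_1,\dots,x_\ell$ are the new coordinates.

Assume that $(*_{k+1})$ fails for every $\ell$, and let $(\xi^\ell,x^\ell)$ be a good vector witnessing this. Put $Z=\{\lambda_{k+1},\dots,\lambda_r\}$. By (4), $F_{\xi^\ell}$ has no pole in $Z$. Its first $\ell$ Taylor coefficients at $u=0$ are $-x_j^\ell/w$, so they have modulus at most $R/w$.

The vectors $\xi^\ell$ are good and lie in a fixed finite-dimensional space. So a subsequence converges to a good vector $\xi$. Having no pole in $Z$ is a linear condition, and each Taylor coefficient is a linear functional on the subspace it defines. Hence $F_\xi$ has no pole in $Z$, and all its Taylor coefficients at $u=0$ are bounded by $R/w$.

It follows that $F_\xi$ has no pole in the disc $|z-\lambda|<w$, which contains $\lambda_k$. This contradicts $(*_k)$. So $(*_{k+1})$ holds for some $\ell$, and $(*_r)$ proves the lemma. ∎

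Now let $t$ be real and cyclic, with $\sigma(t)\subset(0,2)$. Fix real cyclic vectors $e$ for $t$ and $\varphi$ for $t^{\mathsf T}$. Given $\delta,w>0$ and $c_1,\dots,c_L$, define the *bridge* $S$ on vectors $(v_-,v_+,x)\in\mathbb C^d\oplus\mathbb C^d\oplus\mathbb C^L$ by
$$\begin{aligned}
v_-&\mapsto tv_-,\\
x_1&\mapsto c_1x_1+w\varphi^{\mathsf T}v_-,\\
x_j&\mapsto c_jx_j+wx_{j-1}\qquad(2\le j\le L),\\
v_+&\mapsto(t+\delta)v_++wx_Le .
\end{aligned}$$
Put $D=\operatorname{diag}(c_j)$ and $S_0=t\oplus(t+\delta)\oplus D$. Then
$$\|S-S_0\|\le(1+\|e\|_1+\|\varphi\|_1)\,w , \tag{5}$$
independently of the list $(c_j)$.

**Proposition 5.** Let $\tau>0$ and $R\ge1$. Take $\delta$ sufficiently small, then $w$ sufficiently small, and then any sufficiently large $L$. There are
$$c_1,\dots,c_L\in\Delta:=[\min\sigma(t),\ \max\sigma(t)+\delta]\subset(0,2)$$
such that $S$ is a real cyclic $(\tau,R)$-extension of $t$ with $\sigma(S)\subset\Delta$.

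*Proof.* Take $\delta\le\tau/2$ so small that $\Delta\subset(0,2)$ and $\sigma(t)\cap\sigma(t+\delta)=\emptyset$. For any list in $\Delta$, block triangularity gives $\sigma(S)\subset\Delta$. Condition (E1) follows from (5) when $w$ is small.

*Cyclicity.* Let $(v_-,v_+,x)\in\ker(S-\lambda)$. If $x_L=0$, then successively $x=0$ and $\varphi^{\mathsf T}v_-=0$. Since $tv_-=\lambda v_-$ and $\varphi$ is cyclic, $v_-=0$ as well.

If $\lambda\notin\sigma(t+\delta)$, the functional $x_L$ is therefore injective on the kernel. If $\lambda\in\sigma(t+\delta)$, then $e\notin\operatorname{ran}(t+\delta-\lambda)$ forces $x_L=0$, and the kernel is that of $t+\delta-\lambda$. In both cases the kernel has dimension at most one.

*Condition (E2).* Put $t_\delta=t\oplus(t+\delta)$ and $\gamma=\tau/4$. The two spectra are disjoint, so $\mathbb C[t_\delta]=\mathbb C[t]\oplus\mathbb C[t]$. By (5), for small $w$ we have
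$$\|q(S)-q(S_0)\|\le\gamma\qquad\text{for all }q\in\mathcal Q(t_\delta,\gamma),$$
simultaneously for all lists in $\Delta$ of any length.

Given $A_\pm\in\mathcal B(t)$, put $r=\max\rho(A_\pm)\le1$, and choose $q$ by Lemma 1 for $A_-\oplus A_+$. Then $q(D)$ is within $\gamma$ of a diagonal matrix $B$ with $\|B\|\le r$. Hence
$$\|q(S)-A_-\oplus A_+\oplus B\|\le2\gamma .$$
Since $S$ is invertible, $A=q(S)/(1+2\gamma)$ belongs to $\mathcal B(S)$. It is within $4\gamma=\tau$ of $A_-\oplus A_+\oplus B$, and $\rho(A)\le\max_K|q|\le r+\gamma$.

*Condition (E3).* Now $w$ is fixed and the list is still free. Fix $c\in\Delta$. Apply Lemma 4 to $(t,\varphi)$ and to $((t+\delta)^{\mathsf T},e)$. This gives two lists and corresponding matrices $t'_-$ and $t'_+$, of sizes $k$ and $l$. Let $(c_j)$ consist of the first list, then any number greater than $k+l$ of copies of $c$, and then the second list reversed.

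The coordinate projection onto $v_-$ and the first list intertwines $S$ with $t'_-$. The coordinate projection onto $v_+$ and the second list intertwines $S^{\mathsf T}$ with $t'_+$. If $(v,\psi)$ is $R$-admissible, these projections send $v$ and $\psi$ to good vectors. By Lemma 4,
$$v\notin\operatorname{ran}(S-c)^k,\qquad\psi\notin\operatorname{ran}(S^{\mathsf T}-c)^l.$$
Lemma 2 gives (E3). ∎

## 5. Proof of Theorem A

Suppose $t$ is lower bidiagonal, with positive subdiagonal and with diagonal entries in $(0,2)$. We may take $e$ to be the first coordinate vector and $\varphi$ the last. In the order $(v_-,x,v_+)$, the bridge is then a matrix of the same kind. Starting from $t_0=(1)$, Proposition 5 therefore yields a tower of such matrices.

Write $I_n=\{0,\dots,d_n-1\}$. Then $i^-=i$ and $i^+=i+h_n$, where $h_n=d_n+L$ may be any sufficiently large integer. Let $|x|_{\mathbb T}$ be the distance from $x$ to $\mathbb Z$, and put $\beta_n=|h_n\alpha|_{\mathbb T}>0$. Since $\alpha$ is irrational, we can choose $h_n$ for $n\ge1$ so that
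$$\beta_n\le\beta_{n-1}/3,\qquad 2\beta_n<|i\alpha|_{\mathbb T}\quad(0<i<d_n). \tag{6}$$

The maps $\theta(i,y)=(i-1,y)$, defined on $X_n$ for $i\ge1$, are compatible with the embeddings. The bottom cells $\{0\}\times Y\subset X_n$ decrease and have measure $2^{-n}$. The same holds for the top cells. So $\theta$ is an invertible measure-preserving transformation of $X$, modulo null sets.

Bidiagonality means that
$$\widehat{t_n}f=a_n\,(f\circ\theta)+b_nf,\qquad 0\le a_n,b_n\le\Lambda.$$
By (E1), $a_n$ and $b_n$ converge pointwise. Thus $Tf=a\,(f\circ\theta)+bf$ with bounded $a,b\ge0$. By Proposition 3, $T$ is transitive on every $L^p(X)$ with $1\le p<\infty$.

To identify $\theta$ with the rotation, define $\Theta:X\to\mathbb T$ on $X_n$ by
$$\Theta(i,y)=-i\alpha-\sum_{k\ge0:\ y_k=+}h_{n+k}\,\alpha .$$
The series converges uniformly in $\mathbb T$, and the definition is compatible with the embeddings.

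The map $\Theta$ is injective on each $X_n$, by (6). A change in $i$ cannot be compensated by the series, since $\sum_{j\ge n}\beta_j<2\beta_n$. If only $y$ changes, the first changed term dominates the rest, since $\beta_k>\sum_{j>k}\beta_j$.

As $\Theta$ is continuous on each compact set $X_n$, it is a Borel isomorphism onto its image. Moreover $\Theta\circ\theta=\Theta+\alpha$. Transporting $\nu$, $a$ and $b$ by $\Theta$ proves part 1.

For part 2, let $R_\alpha$ be the rotation. Choose a probability measure $\nu_0$ equivalent to $\nu$, and let $\lambda$ be the probability measure proportional to
$$\sum_{k\in\mathbb Z}(1+\varepsilon)^{-|k|}\,\nu_0\circ R_\alpha^k .$$
Then $\lambda$ is equivalent to $\nu$, and
$$(1+\varepsilon)^{-1}\lambda\le\lambda\circ R_\alpha\le(1+\varepsilon)\lambda .$$
It is nonatomic, and it has full support because every orbit is dense.

So $H(x)=\lambda([0,x))$ is a homeomorphism of $\mathbb T$ carrying $\lambda$ to Lebesgue measure, and $h=HR_\alpha H^{-1}$ is $(1+\varepsilon)$-bi-Lipschitz. The isometry
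$$f\mapsto\big(f\,(d\nu/d\lambda)^{1/p}\big)\circ H^{-1}$$
puts $T$ in the required form. Apart from the change of variable, it multiplies $a$ by the bounded function $(d(\lambda\circ R_\alpha)/d\lambda)^{1/p}$. ∎

**Remark (why $\nu$ is not Lebesgue measure).** Our operator stays transitive when $a$ is replaced by $\zeta a$ with $|\zeta|=1$. Indeed, conjugating each $t_n$ by $\operatorname{diag}(\zeta^i)$ gives another tower. The argument of [8, 15] shows that this cannot happen on Lebesgue $L^2$ with $b$ real and nonconstant.

To see this, consider the direct integral over $\zeta$ of the operators $f\mapsto\zeta a\,f(\cdot+\alpha)+bf$. It belongs to the II$_1$ factor of the rotation, and its $k$-th power has trace $\int b^k$. Its Brown measure is therefore not a point mass, so [10] gives a nontrivial invariant projection in the factor. Because the algebra is a factor, almost every fibre of this projection is nontrivial.

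## 6. Proof of Theorem B

**Proposition 6.** Let $t$ be a cyclic nilpotent $d\times d$ matrix with nonnegative entries. For all $\tau$ and $R$, it has a $(\tau,R)$-extension with the same three properties, in which the model $N$ consists only of copies of $t$.

*Proof.* Let $m=d+1$, $0<s<1$ and $u=1-s$. On $(\mathbb C^d)^m$ put $y=t\oplus\dots\oplus t$, and define a nonnegative matrix $V$ by
$$(Vx)_1=tx_1+s^2tx_m,\qquad (Vx)_j=utx_j+s^2x_{j-1}\quad(2\le j\le m).$$
It commutes with $y$. The Cayley–Hamilton theorem over the commutative ring $\mathbb C[t]$ gives
$$(V-y)(V-uy)^{m-1}=s^{2m}y .$$
Thus $V^m=yU$, where $U-s^{2m}I$ is a polynomial in $V$ and $y$ without constant term. It follows first that $V$ is nilpotent, and then that $U$ is invertible.

Consequently $\ker V\subset\ker y$. On $\ker y$ we have $Vx=s^2(0,x_1,\dots,x_{m-1})$, so
$$\ker V=0\oplus\dots\oplus0\oplus\ker t . \tag{7}$$
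Hence $V$ is cyclic, and $U^{-1}\in\mathbb C[V]$. Therefore $y=\eta(V)$ for a polynomial $\eta$ divisible by $z^m$. In particular, $\eta(t)=0$.

For $A_\pm\in\mathcal B(t)$, write $A_\pm=t^2p_\pm(t)$, where $\deg p_\pm<d$ and the coefficients are bounded in terms of $t$. Put
$$q=z^2p_+-\eta^2\,(p_+\circ\eta)+s^{-1}\eta\,(z-u\eta)\,p_- .$$
This polynomial is divisible by $z^2$, and $q(t)=A_+$. As $s\to0$,
$$V=y+O(s),\qquad s^{-1}(V-uy)=t\oplus0\oplus\dots\oplus0+O(s).$$
Hence, uniformly in $A_\pm$,
$$q(V)=V^2p_+(V)-y^2p_+(y)+s^{-1}y(V-uy)p_-(V)=A_-\oplus0\oplus\dots\oplus0+O(s).$$

Fix a small $s$. Choose a coordinate vector $e\notin\operatorname{ran}t$ and a coordinate functional $\varphi^{\mathsf T}$ that does not vanish on $\ker V$. For $w>0$, set
$$S=\begin{pmatrix}V&0\\ w\,e\varphi^{\mathsf T}&t\end{pmatrix}.$$
This matrix is nonnegative and nilpotent. Its kernel is $0\oplus\ker t$, so it is cyclic. Let $I^-$ be the first slot of $V$, and let $I^+$ be the final block $t$.

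For fixed $s$, the polynomials $q$ have bounded degrees and coefficients. So $q(S)\to q(V)\oplus A_+$ uniformly as $w\to0$. Taking $s$ and then $w$ small gives (E1). It also gives (E2), with $B=0$ and $A=q(S)/\max(1,\|q(S)\|)$.

Finally, let $(v,\psi)$ be admissible. We have $\operatorname{ran}V^{md-1}=\ker V$, so (7) and $v|_{I^-}\ne0$ give $v\notin\operatorname{ran}S^{md-1}$. Also, $\psi|_{I^+}\ne0$ gives $\psi\notin\operatorname{ran}(S^{\mathsf T})^d$. Since $S$ has size $md+d$, Lemma 2 gives (E3). ∎

Start from any $t_0$ as in Proposition 6 and build a tower of such extensions. The limit $T$ is positive and transitive.

In (1), $T_n'$ is now an amplification of $t_n$, so $(T_n')^{d_n}=0$. Hence $\|T^{d_n}\|\le4d_n\Lambda^{d_n}\tau_n$. Choose $\tau_n$ so that this is at most $2^{-nd_n}$. Then $T$ is quasinilpotent.

Moreover, $T$ is within $4\tau_0$ of $T_0'$. The latter is $t_0\otimes I$ on $L^p(I_0\times Z)$, for a standard nonatomic $\sigma$-finite space $Z$. Recall that the $L^p$ spaces of all such measure spaces are lattice isometric.

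It remains to approximate $T_\alpha$ by an operator of the form $t_0\otimes I$. As in [4, Section 2], we cut off the weight near $0$. Replace the weight $x$ by $\lfloor kx\rfloor/k$, which changes the operator by at most $1/k$.

The new weight vanishes on $[0,1/k)$, and every orbit visits this interval with bounded gaps. These visits cut the orbits into finite strings, on which only finitely many sequences of weights occur. The new operator is therefore a finite lattice direct sum
$$\bigoplus_i W_i\otimes I_{L^p(Z_i)},$$
where each $W_i$ is a finite nonnegative weighted shift and each $Z_i\subset[0,1/k)$ has positive measure.

Identify each $L^p(Z_i)$ with $L^p(Z)$ by a lattice isometry. Obtain $t_0$ from $\bigoplus_iW_i$ by adding $1/k$ to every subdiagonal entry. Then $t_0$ is nonnegative, nilpotent and cyclic. Transported to $L^p[0,1)$, the operator $T$ satisfies $\|T-T_\alpha\|\le2/k+4\tau_0$, which is arbitrarily small. ∎

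## 7. Proof of Theorem C

In this section, inequalities and absolute values of matrices are entrywise. In a Walsh-type basis the bridge has small negative entries. We remove them by adding a slightly larger direct summand and rotating the basis by a small angle.

Let $\mathcal P$ be the class of real cyclic matrices $t$ with real spectrum and $\|t-I\|<1/2$, each equipped with a real orthonormal basis in which its matrix is strictly positive.

We use the following fact. A real matrix with real spectrum is a limit of real matrices whose spectra are simple, real and disjoint from any given finite set. To see this, triangularize over $\mathbb R$ and perturb the diagonal.

**Proposition 7.** Let $t\in\mathcal P$, with basis $u_1,\dots,u_d$. Let $\tau>0$, $R\ge1$ and $0<\vartheta\le\pi/4$. Then $t$ has a $(\tau,R)$-extension in $\mathcal P$ whose $i$-th basis vector, for $i\le d$, is within $\vartheta$ of $(u_i,u_i,0)/\sqrt2$.

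*Proof.* We may assume $2\tau<1/2-\|t-I\|$. Let $M>0$ be the matrix of $t$ in its basis, and put $M'=M\oplus M$. Let $\Pi>0$ be the Perron projection of $M$. For $s>0$, the matrix
$$M'+s\begin{pmatrix}\Pi&\Pi\\ \Pi&\Pi\end{pmatrix}$$
has real spectrum, because the two summands commute and have real spectra. So there is a matrix $B>M'$, as close to $M'$ as we wish, with simple real spectrum. Fix such a $B$.

Write $B=W\Omega W^{-1}$, with $W$ real and $\Omega$ diagonal. We can arrange that the first column $r$ of $W$ and the first row $\ell^{\mathsf T}$ of $W^{-1}$ are strictly positive Perron vectors. Let $m_0$ be the smallest entry of $r$ and $\ell$. Put $\kappa=\sin^2\vartheta$ and $C=1+1/\kappa$.

Let $S$ be a bridge that is a $(\tau,R)$-extension of $t$. Use the orthonormal basis $\mathcal U$ formed by the vectors $(u_i,u_i,0)/\sqrt2$, the vectors $(u_i,-u_i,0)/\sqrt2$, and the coordinate vectors of $\mathbb C^L$. This change of basis involves only $2d$ coordinates, so it changes $\|\cdot\|$ by a factor of at most $2d$. In this basis,
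$$S=(M'\oplus D)+E,\qquad M'\oplus D\ge0.$$
By (5), $\|E\|$ is as small as we wish when $\delta$ and $w$ are small. Below, subscripts $1,2$ refer to the blocks of sizes $2d$ and $L$. Take $\delta$ and $w$ so small that $C|E_{11}|<B-M'$.

Choose a symmetric matrix $F>C|E|$ with $\|F\|\le3C\|E\|$. For this, slightly increase all entries of $C(|E|+|E|^{\mathsf T})$. Define $\beta\in\mathbb R^L$ by $\beta_j=m_0^{-1}\max_i(F_{12})_{ij}$, so that $\|\beta\|_1\le2d\|F\|/m_0$. Put
$$G=\begin{pmatrix}B&r\beta^{\mathsf T}\\ \beta\ell^{\mathsf T}&D+F_{22}\end{pmatrix}.$$
Then $G-M'\oplus D>C|E|$, and so
$$\kappa\,(G-S)>|E| . \tag{8}$$
If $B$ was chosen close enough to $M'$, and then $\delta$ and $w$ small enough, we also have
$$\|G-M'\oplus D\|<\tau/(2d). \tag{9}$$

Conjugating $G$ by $W\oplus I$ gives the real symmetric matrix
$$\begin{pmatrix}\Omega&e_1\beta^{\mathsf T}\\ \beta e_1^{\mathsf T}&D+F_{22}\end{pmatrix}.$$
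So $G$ has real spectrum. After a small perturbation preserving (8) and (9), its spectrum is simple, real and disjoint from $\sigma(S)$.

Let $t'=S\oplus G$, with both summands written in the original coordinates. It is real and cyclic, with real spectrum. By (9), it satisfies (E1) with $N=D\oplus t\oplus t\oplus D$. Since $\|D-I\|\le\|t-I\|+\delta$, we have $\|t'-I\|<1/2$. The spectra of $S$ and $G$ are disjoint, so $\mathbb C[S]\oplus0\subset\mathbb C[t']$. Hence (E2) and (E3) pass from $S$ to $t'$.

Equip $t'$ with the orthonormal basis
$$(\cos\vartheta\,u,\ \sin\vartheta\,u),\qquad(-\sin\vartheta\,u,\ \cos\vartheta\,u),\qquad u\in\mathcal U .$$
In this basis its matrix is
$$\begin{pmatrix}S+\sin^2\vartheta\,(G-S)&\sin\vartheta\cos\vartheta\,(G-S)\\ \sin\vartheta\cos\vartheta\,(G-S)&S+\cos^2\vartheta\,(G-S)\end{pmatrix}.$$
This is strictly positive, by (8) and the inequality $S\ge-|E|$. Each vector $(\cos\vartheta\,u,\sin\vartheta\,u)$ is within $\vartheta$ of $(u,0)$. ∎

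Start with $t_0=(1)$ and build a tower by Proposition 7, using $\vartheta_n=2^{-n-1}/d_n$. Its limit $T$ is transitive on $L^2(X)$, and $\|T-I\|\le1/2$ in operator norm.

Embed $\mathbb C^{I_n}$ isometrically in $L^2(X)$ by sending $v$ to the function equal to $2^{n/2}v_i$ on $\{i\}\times Y$ and to $0$ off $X_n$. Then $v$ and $(v,v,0)/\sqrt2$ have the same image. So the images $H_n$ increase, and their union is dense.

Let $(u_i^{(n)})_{i\le d_n}$ be the chosen basis of $H_n$. For each $i$, the limit $u_i=\lim_nu_i^{(n)}$ exists, and
$$\|u_i-u_i^{(n)}\|\le2^{-n}/d_n\qquad(i\le d_n).$$
The vectors $u_i$ are orthonormal. Every unit vector of $H_n$ is within $2^{-n}$ of their span, so they form an orthonormal basis of $L^2(X)$. In this basis,
$$\langle Tu_i,u_j\rangle=\lim_n\langle T_nu_i^{(n)},u_j^{(n)}\rangle=\lim_n\langle t_nu_i^{(n)},u_j^{(n)}\rangle\ge0 .$$

Finally, put $Q=e^{T-I}=e^{-1}\sum_kT^k/k!$. Each $u_i$ is cyclic for $T$, so for all $i,j$ some $\langle T^ku_i,u_j\rangle$ is nonzero. Thus all entries of $Q$ are strictly positive. Since $\|Q-I\|\le e^{1/2}-1<1$, the logarithmic series expresses $T$ as a norm limit of polynomials in $Q$. Hence $Q$ is transitive. ∎

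## References

1. Y. A. Abramovich, C. D. Aliprantis, *An Invitation to Operator Theory*, Grad. Stud. Math. 50, AMS, 2002.
2. Y. A. Abramovich, C. D. Aliprantis, G. Sirotkin, V. G. Troitsky, Some open problems and conjectures associated with the invariant subspace problem, *Positivity* 9 (2005), 273–286.
3. C. Badea, Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces, arXiv:2612.11974.
4. F. Chamizo, E. A. Gallardo-Gutiérrez, M. Monsalve-López, A. Ubis, Invariant subspaces for Bishop operators and beyond, arXiv:1812.08059.
5. Claude (Anthropic), A counterexample to the invariant subspace problem on $\ell^2$, Hexagon 2612.00240v1 (2026).
6. A. M. Davie, Invariant subspaces for Bishop's operators, *Bull. London Math. Soc.* 6 (1974).
7. A. Flattot, Hyperinvariant subspaces for Bishop-type operators, *Acta Sci. Math. (Szeged)* 74 (2008).
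8. E. A. Gallardo-Gutiérrez, M. Monsalve-López, All Bishop operators have hyperinvariant subspaces, arXiv:2612.00252.
9. S. Grivaux, Invariant subspaces and tridiagonal operators on $\ell_p$ spaces, *Bull. Sci. Math.* 126 (2002).
10. U. Haagerup, H. Schultz, Invariant subspaces for operators in a general II$_1$-factor, *Publ. Math. IHÉS* 109 (2009).
11. D. A. Herrero, *Approximation of Hilbert Space Operators*, Vol. I, Pitman, 1982.
12. D. Mathur, D. Gupta, Bounded linear operators without non-trivial closed invariant subspaces on $L^p(\mathbb N\times[0,1),\mathbb C)$ for $1<p<\infty$, arXiv:2612.12033.
13. OpenAI, Invariant-projection counterexamples for every irrational rotation, preprint (2026), github.com/openai/math.
14. G. Sirotkin, A modification of Read's transitive operator, *J. Operator Theory* 55 (2006).
15. A. Tcaciuc, Hyperinvariant subspaces for Bishop operators on $L^p[0,1)$, arXiv:2612.04221.
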